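\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Benjamini--Schramm limits of Betti numbers -- convergence under lower curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

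\begin{abstract}
We prove that normalized Betti numbers converge along Benjamini--Schramm convergent sequences of manifolds with sectional curvature bounded below, provided the reciprocal volume of unit balls is uniformly integrable. For the first Betti number a lower Ricci bound suffices. Unlike earlier results, ours need neither an upper curvature bound nor a bound on the injectivity radius. The limit is an $L^2$--Betti number defined by the limit measure alone, which answers a question of Abert, Bergeron, Biringer and Gelander.
\end{abstract}

\section{Introduction}
This paper studies when the Betti numbers of a Riemannian manifold, counted per unit volume, are determined by the statistics of its local geometry. We show that this is the case if the curvature is bounded below and collapsed regions are rare.

A manifold $M$ of finite volume, with a uniformly distributed base point, defines a probability measure $\mu_M$ on pointed spaces. Following \cite{BS}, one says that $(M_j)$ \emph{BS--converges} to $\mu$ if $\mu_{M_j}\to\mu$ weakly. The basic result on Betti numbers goes back to Elek \cite{Elek} and Bowen \cite{Bowen} and was completed in \cite[Theorem 1.2]{ABBG}: the quotients $b_k(M_j)/\Vol M_j$ converge if the $M_j$ are compact and have uniform two-sided curvature bounds and a uniform lower bound on the injectivity radius. In \cite{ABBG} the last condition is removed for two classes of nonpositively curved manifolds, which cover irreducible locally symmetric spaces. The authors ask, in Section 1.1 of that paper, for an intrinsic definition of $L^2$--Betti numbers of the limit measure that is compatible with their convergence theorem for locally symmetric spaces. (For uniformly thick locally symmetric spaces see \cite{7}, for random complexes \cite{Schroedl}, and for further related results \cite{DiCerboStern,Luckhardt}.)

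We give such a definition, denoted by $\beta_k(\mu)$, and prove the compatibility in Corollary \ref{cor:sym}. Our main result, Theorem \ref{main}, reaches well beyond nonpositive curvature. Put $V(x):=\Vol B(x,1)$, let $(M_j)$ BS--converge to $\mu$ with respect to the measured Gromov--Hausdorff topology, and assume that
\begin{equation}\label{UI}
\lim_{v\to0}\ \limsup_{j\to\infty}\ \frac1{\Vol M_j}\int_{\{V\le v\}}V^{-1}=0 .
\end{equation}
If $\sec\ge-1$, or if $\Ric\ge-(n-1)$ and $k\le1$, then
\begin{equation}\label{limit}
\lim_{j\to\infty}\frac{b_k(M_j)}{\Vol M_j}=\beta_k(\mu).
\end{equation}
Condition \eqref{UI} is void for noncollapsed sequences. For $k=1$ and smooth BS--convergence, Theorem \ref{thm:heat} identifies $\beta_1(\mu)$ with the mean density of square integrable harmonic $1$--forms.

The earlier proofs model a manifold by the nerve of a cover by convex balls of fixed size. Such covers are not available here. We work instead with the rank of the map induced in homology by an inclusion of two Rips complexes. This rank is a local statistic, and it disregards the collapsed part up to an error controlled by \eqref{UI}.

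To our knowledge, \eqref{limit} is the first convergence theorem for normalized Betti numbers under a one-sided curvature bound. The examples at the end of Section \ref{sec3} show that neither \eqref{UI} nor the restriction on the degree under a Ricci bound can be dropped.

\section{Rips complexes and semigroup estimates for ranks}\label{sec2}
All manifolds are connected, complete, without boundary and of dimension $n\ge2$, and they satisfy $\Ric\ge-(n-1)$. Those called $M$ or $M_j$ have finite volume. Homology has real coefficients, $0\le k\le n$, and for $U\subset U'$ we write
$$b_k(U,U'):=\rk\big(H_k(U)\to H_k(U')\big).$$
This number is nondecreasing in $U$ and nonincreasing in $U'$. The open $R$--neighbourhood of a set $A$ is denoted by $A^R$. Positive constants $c,C$ depend on $n$ only, and further dependence is shown by subscripts.

Let $\MM_n$ be the space of pointed measured Gromov--Hausdorff limits $(X,d,m,o)$, with $m\ne0$, of such manifolds equipped with their volume measures. BS--convergence means weak convergence of probability measures on $\MM_n$. It is implied by BS--convergence for the topology of smooth pointed convergence, see \cite[Section 2]{ABBG}.

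The Bishop--Gromov inequality holds on every $X\in\MM_n$. Hence spheres are null sets, $V(x)=m(B(x,1))$ is continuous under convergence in $\MM_n$, and for $r\le1$ and $d(x,y)\le R$ we have
\begin{equation}\label{BG}
c\,r^nV(x)\le m(B(x,r))\le Cr^n,\qquad m(B(x,R))+V(y)\le C_RV(x).
\end{equation}
We set $X[v]:=\{V>v\}$ and fix $c_0=c_0(n)\in(0,1)$ such that $V(y)\ge2c_0V(x)$ whenever $d(x,y)\le1$.

Our first goal is the definition of $\beta_k(\mu)$. The Rips complex $R_r(S)$ of a set $S\subset X$ has as simplices the finite subsets of diameter less than $r$. Fix parameters $\pi=(v,w,s,r,\lambda)$ with $0<w\le v$, $0<r\le s\le1$ and $\lambda>0$. Let $P$ be the Poisson process on $X\times[1,2]$ with intensity $\lambda\,m\otimes du$, and put
$$P_v:=\{x:(x,u)\in P,\ V(x)>uv\},\qquad K:=R_r(P_v)\subset L:=R_s(P_w).$$
We need four matrices. Let $A_0$ be the identity on the $k$--chains of $K$, let $A_1$ be the boundary matrix $\partial_k$ of $K$, and let $A_2$ be the boundary matrix $\partial_{k+1}$ of $L$. Finally, $A_3$ arises from $A_2$ by deleting the rows that belong to simplices of $K$. If $L$ is finite, the $k$--boundaries of $L$ that lie in $K$ form a space of dimension $\rk A_2-\rk A_3$, so that
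\begin{equation}\label{four}
b_k(K,L)=\rk A_0-\rk A_1-\rk A_2+\rk A_3 .
\end{equation}

In general, each of these matrices $A$ has finitely supported rows. Let $\Pi_A$ be the orthogonal projection onto their closed span in $\ell^2$. Set
$$\varphi(o,x):=\frac{(1-d(o,x))_+}{\int_X(1-d(y,x))_+\,dm(y)},$$
and let $\varphi(o,\sigma)$ be the mean of $\varphi(o,\cdot)$ over the vertices of the simplex $\sigma$. For any probability measure $\mu$ on $\MM_n$ we define
\begin{equation}\label{rank}
\rk_\mu A:=\int_{\MM_n}\EE\sum_\sigma\varphi(o,\sigma)\,(\Pi_A\delta_\sigma\mid\delta_\sigma)\,d\mu ,
\end{equation}
where $\sigma$ runs through the columns of $A$ and $\EE$ refers to $P$. By \eqref{BG}, $\EE\sum_\sigma\varphi(o,\sigma)\le C_\pi$. Let $\beta_k^\pi(\mu)$ be the right-hand side of \eqref{four} with $\rk_\mu$ in place of $\rk$. The \textbf{$L^2$--Betti number} of $\mu$ is
\begin{equation}\label{def}
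\beta_k(\mu):=\limsup_{v\to0}\,\limsup_{w\to0}\,\limsup_{s\to0}\,\limsup_{r\to0}\,\limsup_{\lambda\to\infty}\ \beta_k^\pi(\mu).
\end{equation}
Since $\int\varphi(o,\sigma)\,dm(o)=1$, we have $\beta^\pi_k(\mu_M)=\EE\,b_k(K,L)/\Vol M$.

\begin{remark}
No approximating sequence enters \eqref{def}. The double limit over images follows the definitions of $L^2$--Betti numbers by Cheeger and Gromov \cite{CG} and Gaboriau \cite{Gaboriau}. Sampling by Poisson processes is taken from \cite{Bowen,ABBG}.
\end{remark}

The first part of the next proposition is L\"uck's determinant argument \cite{Lueck}, and the second is a variant of Elek's theorem \cite{Elek}.

\begin{proposition}\label{prop:rank}
\begin{enumerate}[(i)]
\item Let $A$ be an integer matrix with $N$ columns and $\|A\|^2\le B$, where $B\ge1$. For $0<\theta<1$, the matrix $A^*A$ has at most $N\log B/|\log\theta|$ eigenvalues in $(0,\theta]$. In particular, for $t>1$,
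\begin{equation}\label{lueck}
0\le\rk A-\tr\big(I-e^{-tA^*A}\big)\le N\Big(\frac{2\log B}{\log t}+e^{-\sqrt t}\Big).
\end{equation}
\item If $(M_j)$ BS--converges to $\mu$, then $\beta_k^\pi(\mu_{M_j})\to\beta_k^\pi(\mu)$ for every $\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The product of the nonzero eigenvalues of $A^*A$ is a positive integer. If $l$ of them are at most $\theta$, then $1\le\theta^lB^N$. Taking $\theta=t^{-1/2}$ gives \eqref{lueck}.

(ii) Let $A$ be one of the four matrices, and obtain $A^{(D)}$ by replacing all rows with more than $D$ nonzero entries by zero. Columns have at most $k+2$ nonzero entries, so $\|A^{(D)}\|^2\le B:=(k+2)D$. Put $H:=(A^{(D)})^*A^{(D)}$, and let $F_{D,t}$ be the integrand in \eqref{rank} with $I-e^{-tH}$ in place of $\Pi_A$. By monotone convergence,
$$\rk_\mu A=\lim_{D\to\infty}\lim_{t\to\infty}\int F_{D,t}\,d\mu .$$
For the measures $\mu_M$ both limits are uniform in $M$. Indeed, the number of points of $P$ in a unit ball is a Poisson variable of mean at most $C\lambda$. Thus the expected number of columns is at most $C_\pi\Vol M$, and the expected number of deleted rows is at most $\epsilon_D\Vol M$, with $\epsilon_D\to0$ independently of $M$. Now use \eqref{lueck}.

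It remains to see that the bounded function $F_{D,t}$ is continuous on $\MM_n$. By uniform approximation on $[0,B]$ we may replace $I-e^{-tH}$ by a polynomial in $H$. The sum over $\sigma$ then involves only the points of $P$ over some ball $\Omega=B(o,R)$, and its expectation has the form
$$e^{-\lambda m(\Omega)}\sum_{N\ge0}\frac{\lambda^N}{N!}\int_{(\Omega\times[1,2])^N}\Phi_N\,d(m\otimes du)^N ,$$
with $|\Phi_N|$ bounded by a fixed polynomial in $N$. Realize a convergent sequence in $\MM_n$ inside one proper metric space. Then the measures converge weakly on $\Omega$. The values of $\Phi_N$ converge along convergent configurations $(x_i,u_i)$, unless in the limit some distance equals $0$, $r$, $s$ or $R$, or some $V(x_i)$ equals $u_iv$ or $u_iw$. These exceptions form a null set, so each term of the series converges, and so does the sum.
\end{proof}

Next we compare Rips complexes with the manifold itself. A function $\omega$ on $(0,1]$ with $0<\omega(\epsilon)\le\epsilon$ is called a \textbf{$k$--modulus} on $G\subset M$ if the maps
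$$\tilde H_i\big(B(x,\omega(\epsilon))\big)\to\tilde H_i\big(B(x,\epsilon)\big)$$
in reduced homology vanish for all $x\in G$, $\epsilon\le1$ and $i\le k$. Recovering homology from a nested pair of Rips complexes is a familiar device in computational topology, see \cite{ChazalOudot}.

\begin{proposition}\label{prop:rips}
Let $\omega$ be a $k$--modulus on $G$. There are $s_0>0$ and, for $s\le s_0$, numbers $0<r_0(s)\le s/4$, depending on $k$ and $\omega$ only, with the following property. If $s\le s_0$, $r\le r_0(s)$, and $S\subset T\subset G$ are finite sets with $S^1\subset T^{r/3}$, then
$$b_k(S^{r/3},T^1)\le b_k\big(R_r(S),R_s(T)\big)\le b_k(S^1,T^{r/3}).$$
\end{proposition}

\begin{proof}
We compute the homology of open sets with singular simplices of diameter less than $r/3$. Send each point of $S^{r/3}$ to a nearest point of $S$. Applied to the vertices of singular simplices, this gives a chain map $g_S$ from $S^{r/3}$ to $R_r(S)$. Define $g_T$ in the same way.

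Given $\epsilon\le1$, put $\epsilon_{k+1}:=\epsilon$ and $\epsilon_i:=\omega(\epsilon_{i+1})/2$. On a Rips complex with vertices in $G$ and scale at most $\epsilon_0$ we construct a chain map $f_\epsilon$ to singular chains, in degrees up to $k+1$. It fixes the vertices, and it maps an $i$--simplex $\sigma$ into $B(x_\sigma,\epsilon_i)$, where $x_\sigma$ is a vertex of $\sigma$. This is possible by induction: if $\dim\sigma=i+1$, then $f_\epsilon(\partial\sigma)$ is a reduced cycle in $B(x_\sigma,2\epsilon_i)$ and therefore bounds in $B(x_\sigma,\epsilon_{i+1})$.

Let $s_0$ be the number $\epsilon_0$ for $\epsilon=1$. We claim that the composition
$$H_k(S^{r/3})\xrightarrow{g_S}H_k(R_r(S))\to H_k(R_s(T))\xrightarrow{f_1}H_k(T^1)$$
is induced by the inclusion, which gives the first inequality. For a singular $i$--simplex $\sigma$, $i\le k$, let $x_\sigma\in S$ be the image of its first vertex. Inductively, $\sigma-f_1g_S\sigma-h\partial\sigma$ is a reduced cycle in $B(x_\sigma,2\epsilon_i)$, and we let $h\sigma$ be a filling of it in $B(x_\sigma,\epsilon_{i+1})$. Then $h$ is the required chain homotopy.

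Let $r_0(s)$ be the number $\epsilon_0$ for $\epsilon=s/4$, and consider
$$H_k(R_r(S))\xrightarrow{f_{s/4}}H_k(S^1)\to H_k(T^{r/3})\xrightarrow{g_T}H_k(R_s(T)).$$
For a simplex $\sigma$ of $R_r(S)$, the points of $T$ within distance $s/4+r/3$ of a vertex of $\sigma$ span a simplex of $R_s(T)$. These simplices form an acyclic carrier for both $g_Tf_{s/4}$ and the inclusion. So the two maps agree on $H_k$, and the second inequality follows.
\end{proof}

\begin{theorem}\label{thm:abstract}
Let $(M_j)$ BS--converge to $\mu$, and assume:
\begin{enumerate}[(A)]
\item For every $w>0$ the sets $M_j[w]$ have a common $k$--modulus.
\item The numbers $b_k(M_j)$ are finite for large $j$, and
$$e(v,w):=\limsup_{j\to\infty}\frac{|b_k(M_j[v],M_j[w])-b_k(M_j)|}{\Vol M_j}$$
satisfies $\lim_{v\to0}\limsup_{w\to0}e(v,w)=0$.
\end{enumerate}
Then \eqref{limit} holds, and each $\limsup$ in \eqref{def} may be replaced by $\liminf$.
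\end{theorem}

\begin{proof}
Fix $v$ and $w\le c_0^2v$, choose $s,r$ as in Proposition \ref{prop:rips} for $G=M_j[w]$, and write $M=M_j$. Take a maximal $r/6$--separated subset of $M[v/c_0]$. Add to $P_v$ those of its points $z$ for which $B(z,r/6)$ contains no point of $P$, and call the result $S$. Do the same for $P_w$, and let $T$ be the union of the result with $S$. As $B(z,r/6)\subset M[2v]$ in the first case, and likewise in the second, we get
$$M[v/c_0]\subset S^{r/3},\qquad S^1\subset M[c_0v]\subset M[w/c_0]\subset T^{r/3},\qquad T^1\subset M[c_0w].$$
Proposition \ref{prop:rips} yields
$$b_k\big(M[v/c_0],M[c_0w]\big)\le b_k\big(R_r(S),R_s(T)\big)\le b_k\big(M[c_0v],M[w/c_0]\big).$$

By \eqref{BG} there are at most $C_{w,r}\Vol M$ candidates $z$, at most $C_{w,r}$ of them lie in any unit ball, and each is added with probability at most $e^{-a\lambda}$, where $a=a(n,w,r)>0$. By the Cauchy--Schwarz inequality, the expected number of simplices of dimension at most $k+1$ containing an added point is at most
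$$C_{w,r}\,(1+\lambda)^{k+1}e^{-a\lambda/2}\Vol M=:\eta(\lambda)\Vol M .$$
Only the rows and columns of these simplices are new in the matrices in \eqref{four}. Together with Proposition \ref{prop:rank}(ii) this gives
$$\limsup_{j\to\infty}\Big|\frac{b_k(M_j)}{\Vol M_j}-\beta_k^\pi(\mu)\Big|\le e(v/c_0,c_0w)+e(c_0v,w/c_0)+4\eta(\lambda).$$
The right-hand side tends to zero in the order of limits of \eqref{def}. Hence $b_k(M_j)/\Vol M_j$ is a Cauchy sequence, and $\beta_k^\pi(\mu)$ tends to its limit.
\end{proof}

\section{Convergence of normalized Betti numbers}\label{sec3}
We now verify (A) and (B) from curvature bounds. In the next two propositions we assume that
\begin{equation}\label{curv}
\sec\ge-1,\qquad\text{or}\qquad\Ric\ge-(n-1)\ \text{ and }\ k\le1 .
\end{equation}
The first one collects known local facts. In the Ricci case they rest on arguments of Anderson \cite{Anderson} and Gromov \cite[Chapter 5]{GromovBook}, which we include in the form we need.

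\begin{proposition}\label{prop:local}
\begin{enumerate}[(1)]
\item The set $M[w]$ has a $k$--modulus depending on $n$ and $w$ only.
\item We have $b_i(B(x,\rho),B(x,5\rho))\le C_\rho$ for all $x\in M$, $\rho>0$ and $i\le k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sec\ge-1$. Then (2) is the local form of Gromov's Betti number theorem \cite{Gromov,Abresch}, and (1) is the local form of the contractibility theorem of Grove and Petersen \cite{GP}. The latter follows by compactness from the concave functions in \cite[Section 4]{Kapovitch}: if $(M_i,x_i)$ converge without collapse and $\epsilon>0$, there is $\delta>0$ such that, for large $i$, a contractible convex set lies between $B(x_i,\delta)$ and $B(x_i,\epsilon)$.

In the Ricci case only degree one matters, since balls are connected. Let $\Gamma$ be the image of $H_1(B(x,a);\ZZ)$ in $H_1(B(x,a);\RR)$. Consider the cover of $B(x,a)$ with deck group $\Gamma$, fix a lift $\hat x$ of $x$, and put $|\gamma|:=d(\hat x,\gamma\hat x)$. Balls about $\hat x$ of radius less than $a$ are relatively compact, so volume comparison applies to them. Subdividing loops shows that the image of $H_1(B(x,\rho))$ is spanned by elements with $|\gamma|\le\frac52\rho$.

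For (1), take $a=\epsilon$ and suppose that $\gamma\ne0$ and $|\gamma|\le3\delta$. Lift $B(x,\epsilon/4)$ along minimal geodesics to a measurable subset of $B(\hat x,\epsilon/4)$. Its translates by $l\gamma$, $0\le l\le\epsilon/(12\delta)$, are disjoint and lie in $B(\hat x,\epsilon/2)$. By \eqref{BG}, $w\epsilon/\delta\le C$. Thus $\omega(\epsilon)=\min\{1,cw\}\,\epsilon$ is a $1$--modulus.

For (2), take $a=5\rho$, and let $F$ be a maximal $\rho/2$--separated subset of $\{|\gamma|\le3\rho\}$. Volume comparison gives $\#F\le C_\rho$. By induction on the number of terms, each sum of elements with $|\gamma|\le\frac52\rho$ differs from an element of $\langle F\rangle$ by some $\gamma'$ with $|\gamma'|<\rho/2$. There are only finitely many such $\gamma'$. Hence the image of $H_1(B(x,\rho))$ lies in the real span of $F$.
\end{proof}

Let $\cN(A)$ be the largest cardinality of a $1$--separated subset of $A\subset M$. From \eqref{BG} we get
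\begin{equation}\label{pack}
\cN(A)\le C\int_{A^1}V^{-1},\qquad \cN(A^R)+\int_{A^R}V^{-1}\le C_R\,\cN(A).
\end{equation}
From now on $R:=10^{n+1}$.

\begin{proposition}\label{prop:MV}
If $M$ is compact and $U\subset U'$ are open sets with $U^R\subset U'$, then
$$|b_k(M)-b_k(U,U')|\le C\,\cN(M\setminus U).$$
\end{proposition}

The proof uses Gromov's covering lemma \cite{Gromov,Abresch}: given finitely many chains of open sets $B_a^0\subset\dots\subset B_a^{i+1}$, and writing $B_J^t=\bigcap_{a\in J}B_a^t$, one has
\begin{equation}\label{cover}
b_i\Big(\bigcup_aB_a^0,\bigcup_aB_a^{i+1}\Big)\le\sum_{t=0}^i\sum_{l=0}^i\sum_{\#J=l+1}b_{i-l}(B_J^t,B_J^{t+1}).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:MV}]
We first show that
\begin{equation}\label{content}
b_i(A,A^R)\le C\,\cN(A)\qquad(A\subset M,\ i\le k).
\end{equation}
Choose a maximal $1$--separated set $\{x_a\}$ in $A$ and put $B_a^t=B(x_a,10^t)$. At most $C\cN(A)$ of the sets $B_J^t$ in \eqref{cover} are nonempty. For these, and for $a\in J$, we have $B_J^t\subset B(x_a,10^t)\subset B(x_a,5\cdot10^t)\subset B_J^{t+1}$. So \eqref{content} follows from Proposition \ref{prop:local}(2).

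Put $Z:=M\setminus U$. By the Mayer--Vietoris sequence of $M=U\cup Z^1$, the kernel of $H_k(U)\to H_k(M)$ lies in the image of $H_k(U\cap Z^1)$. Therefore
$$b_k(U,U')\le b_k(M)+b_k(U\cap Z^1,U')\le b_k(M)+C\cN(Z).$$

For the other inequality let $Y:=\{R<d(\cdot,Z)<R+1\}$ and $A:=Z^{2R+1}$. The cover of $M$ by $\{d(\cdot,Z)>R\}$ and $Z^{R+1}$ refines the cover by $U$ and $A$. Hence the connecting map $H_k(M)\to H_{k-1}(U\cap A)$ factors through $H_{k-1}(Y)$. Since $Y^R\subset U\cap A$, its rank is at most $C\cN(Z)$. Its kernel is the sum of the images of $H_k(U)$ and $H_k(A)$, which have dimension at most $b_k(U,U')$ and $C\cN(Z)$, respectively.
\end{proof}

\begin{theorem}\label{main}
Let $(M_j)$ BS--converge to $\mu$. Then $b_k(M_j)/\Vol M_j\to\beta_k(\mu)$ in each of the following cases:
\begin{enumerate}[(i)]
\item $\sec\ge-1$ and \eqref{UI} holds,
\item $\Ric\ge-(n-1)$, $k\le1$ and \eqref{UI} holds,
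\item $n\ge4$ and $-1\le\sec\le-a^2$ for some fixed $a>0$.
\end{enumerate}
\end{theorem}

In case (iii) the existence of the limit, for smooth BS--convergence, is \cite[Theorem 1.6]{ABBG}. What we add there is its value.

\begin{proof}
Condition (A) of Theorem \ref{thm:abstract} is Proposition \ref{prop:local}(1), so we have to check (B).

In cases (i) and (ii), \eqref{UI} and \eqref{pack} force $M_j$ to be compact for large $j$. If $w\le cv$, then $M_j[v]^R\subset M_j[w]$, and Proposition \ref{prop:MV} gives
$$|b_k(M_j)-b_k(M_j[v],M_j[w])|\le C\int_{\{V\le Cv\}}V^{-1}.$$
Thus (B) follows from \eqref{UI}.

In case (iii) write $M=M_j$ and $E_\epsilon=\{\inj\ge\epsilon\}$. For $\epsilon\le\epsilon(n)$, the complement of $E_\epsilon$ consists of cusps, which are products with a half-line, and of $\tau(\epsilon)$ tubes, which are disc bundles over circles \cite[\S10]{BGS}. Hence $H_*(M,E_\epsilon)$ has total dimension at most $2\tau(\epsilon)$. By the estimate for tubes with short cores in \cite[Section 3]{ABBG}, which needs $n\ge4$, we have $\tau(\epsilon)/\Vol M\to0$ as $\epsilon\to0$, uniformly in $j$.

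Now $V\ge c\epsilon^n$ on $E_\epsilon$, and by \cite{CGT} the injectivity radius on $M[v]$ is bounded below in terms of $n$ and $v$. So there are $\epsilon'\le\epsilon=Cv^{1/n}$, independent of $j$, such that $E_\epsilon\subset M[v]\subset E_{\epsilon'}\subset M[w]$ for all small $w$. It follows that
$$b_k(M)-2\tau(\epsilon)\le b_k(E_\epsilon,M)\le b_k(M[v],M[w])\le b_k(E_{\epsilon'})\le b_k(M)+2\tau(\epsilon'),$$
which proves (B).
\end{proof}

We can now answer the question from \cite{ABBG}.

\begin{corollary}\label{cor:sym}
Let $X$ be an irreducible symmetric space of noncompact type and dimension at least four, scaled so that $\sec\ge-1$. If manifolds $M_j$ of finite volume with universal cover $X$ BS--converge smoothly to $\mu$, then \eqref{limit} holds for all $k$.
\end{corollary}

\begin{proof}
In rank one this is Theorem \ref{main}(iii). In higher rank the limit exists by \cite[Theorem 1.3]{ABBG}, so we may pass to a subsequence that is either constant or consists of distinct manifolds. A constant sequence satisfies (B), since $b_k(M)$ is finite \cite{BGS} and the relatively compact sets $M[v]$ exhaust $M$. Distinct manifolds BS--converge to $X$ by \cite[Theorem 4.4]{7}. By \cite[Corollary 1.4]{ABBG} the limit is then the same as along a tower of covers of a compact quotient converging to $X$, and to such a tower Theorem \ref{main}(i) applies.
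\end{proof}

One cannot replace \eqref{def} by the density of square integrable harmonic forms in this corollary: on an oriented manifold with cusps, the volume form is such a form although $b_n=0$. Under \eqref{UI}, however, the analytic description is correct in degree one. We have not proved it in higher degrees. Let $\Delta^1\ge0$ be the Hodge Laplacian on $1$--forms, and let $p_t(x)$ be the trace of the kernel of $e^{-t\Delta^1}$ at $(x,x)$.

\begin{theorem}\label{thm:heat}
Assume that $\Ric\ge-(n-1)$, that \eqref{UI} holds, and that $(M_j)$ BS--converges smoothly to $\mu$. Then
$$\lim_{j\to\infty}\frac{b_1(M_j)}{\Vol M_j}=\beta_1(\mu)=\lim_{t\to\infty}\int p_t(o)\,d\mu .$$
\end{theorem}

\begin{proof}
As before, we may assume that the $M_j$ are compact. Semigroup domination \cite{HSU} gives $|e^{-\Delta^1}\alpha|\le e^{n-1}e^{-\Delta}|\alpha|$. With the heat kernel bound of \cite{LiYau} we obtain $\|V^{1/2}e^{-\Delta^1}\|_{L^2\to L^\infty}\le C$. So $p_t\le C/V$ for $t\ge2$. The inequality $\|fT\|_{\HS}\le C\|f\|_2\|T\|_{L^2\to L^\infty}$ from \cite[Proposition 2.6]{HRS} yields
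\begin{equation}\label{HS}
\|1_Ae^{-\Delta^1}\|_{\HS}^2\le C\int_AV^{-1}.
\end{equation}
By finite propagation speed \cite{CGT}, $p_t(o)$ is continuous under smooth pointed convergence. Hence \eqref{UI} implies that $\tr e^{-t\Delta^1}/\Vol M_j\to\int p_t(o)\,d\mu<\infty$ for $t\ge2$.

Let $W_\theta$ be the span of the eigenforms with eigenvalue at most $\theta\le1$. Then
$$b_1(M_j)\le\tr e^{-t\Delta^1}\le\dim W_\theta+e^{-(t-2)\theta}\tr e^{-2\Delta^1}.$$
It therefore suffices to find, for each $\epsilon>0$, some $\theta>0$ such that
\begin{equation}\label{goal}
\dim W_\theta\le b_1(M_j)+C\epsilon\Vol M_j\qquad\text{for all large }j.
\end{equation}

Call $x$ \emph{$\rho$--good} if $\inj(x)>\rho$ and $|\sec|\le\rho^{-2}$ on $B(x,\rho)$, and let $Z\subset M_j$ be the set of the other points. Each pointed manifold has a neighbourhood in the smooth topology on which all points of $B(o,1)$ are $\rho$--good for all small $\rho$. Thus $\limsup_j\Vol(Z^1)/\Vol M_j\to0$ as $\rho\to0$. By \eqref{UI} and \eqref{pack} we can fix $\rho\le1$ such that $\cN(Z)\le\epsilon\Vol M$ for $M=M_j$ and large $j$. Put $U_a:=\{d(\cdot,Z)>a\}$.

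Since $V\ge c\rho^n$ on $U_0$, we may choose $s\le\rho/4$ and $r$ as in Proposition \ref{prop:rips} for $G=U_0$. Let $T$ be a maximal $r/3$--separated subset of $U_0$, and put $S:=T\cap U_{R+1}$, $K:=R_r(S)$ and $L:=R_s(T)$. Propositions \ref{prop:rips} and \ref{prop:MV} give
$$b_1(K,L)\le b_1(U_R,U_0)\le b_1(M)+C\epsilon\Vol M .$$
Below, constants $C'$ may depend on all these choices, but not on $j$ or $\theta$. The complex $L$ has degree at most $C'$ and at most $C'\Vol M$ vertices. By Proposition \ref{prop:rank}(i) there is $\kappa>0$, independent of $j$, such that the coboundary operators $d_L$ on $1$--cochains of $L$ and $d_K$ on $0$--cochains of $K$ each have at most $\epsilon\Vol M$ singular values in $(0,\kappa]$. We call the corresponding singular vectors \emph{small}.

Let $\alpha\in W_\theta$ with $\|\alpha\|_2=1$, so that $\|d\alpha\|_2,\|d^*\alpha\|_2\le\sqrt\theta$. For $x\in T$ the ball $B=B(x,\rho)$ is uniformly bi-Lipschitz to a Euclidean ball. The $L^2$ Poincar\'e lemma \cite{IL} provides a function $f_x$ on $B$, linear in $\alpha$, with
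$$\|f_x\|_{L^2(B)}\le C'\|\alpha\|_{L^2(B)},\qquad\|\alpha-df_x\|_{L^2(B)}\le C'\|d\alpha\|_{L^2(B)} .$$
Orient the edges of $L$, and let $q(xy)$ be the mean of $f_x-f_y$ over $B(x,3s)$. By the Poincar\'e inequality for functions, the $L^2$--norm of $f_x-f_y-q(xy)$ on this ball is at most $C'\|d\alpha\|_{L^2(B(x,2\rho))}$. Summing around triangles, we get $\|d_Lq\|\le C'\sqrt\theta$. Also $\|q\|\le C'$.

We now impose linear conditions on $\alpha$. First, we require $q$ to be orthogonal to the small vectors of $d_L$. Its orthogonal projection $z$ onto the cocycles then satisfies $\|q-z\|\le C'\sqrt\theta$. Second, we require $z|_K$ to be a coboundary, which amounts to at most $b_1(K,L)$ conditions. Write $z|_K=d_Ku$ with $u\perp\ker d_K$. Third, we require $u$ to be orthogonal to the small vectors of $d_K$, so that $\|u\|\le C'$.

Take $C'$--Lipschitz functions $\chi_x\ge0$, $x\in S$, supported in $B(x,r/2)$ and with sum one on $U_{R+2}$. Put $f:=\sum_x\chi_x(f_x+u(x))$. Two of the supports meet only if their centres span an edge of $K$, so the estimates above give
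$$\|f\|_{L^2(U_{R+2})}\le C',\qquad\|\alpha-df\|_{L^2(U_{R+2})}\le C'\sqrt\theta .$$
Finally, we require $f$ to have mean zero on the unit balls about a maximal $1$--separated subset of $Y:=\{R+3\le d(\cdot,Z)\le R+4\}$. These are at most $C\epsilon\Vol M$ conditions. The Poincar\'e constant of unit balls depends on $n$ only \cite{Buser}, so $\|f\|_{L^2(Y)}\le C$ once $\theta$ is small.

Let $W'\subset W_\theta$ be the subspace cut out by all these conditions. Its codimension is at most $b_1(M)+C\epsilon\Vol M$. With $\chi:=\min\{1,(d(\cdot,Z)-R-3)_+\}$, every unit vector $\alpha\in W'$ satisfies
$$\int\chi|\alpha|^2=\big(\alpha\mid\chi(\alpha-df)\big)+(d^*\alpha\mid\chi f)-(\alpha\mid f\,d\chi)\le C'\sqrt\theta+C\|\alpha\|_{L^2(Y)} .$$
Put $A:=Z^{R+5}$. The left-hand side is at least $1-\|1_A\alpha\|_2^2$. For small $\theta$ we conclude that $\|1_A\alpha\|_2\ge c$, with $c$ depending on $n$ only. Summing over an orthonormal basis of $W'$ and using \eqref{HS} and \eqref{pack}, we obtain
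$$c^2\dim W'\le e^2\|1_Ae^{-\Delta^1}\|_{\HS}^2\le C\epsilon\Vol M .$$
This proves \eqref{goal}.
\end{proof}

For orientable manifolds, Poincar\'e duality extends the convergence in Theorem \ref{main}(ii) to the degrees $n-1$ and $n$. We close with examples that mark the limits of these results.

\begin{example}
\begin{enumerate}[(i)]
\item A Ricci bound does not suffice in any degree $2\le k\le n-2$. Perelman \cite{Perelman} constructed compact $4$--manifolds with $\Ric>0$, bounded diameter, volume bounded below and $b_2\to\infty$. Their products with a flat torus $T^{n-4}$ satisfy \eqref{UI} and have a BS--convergent subsequence, along which $b_k/\Vol\to\infty$.
\item Condition \eqref{UI} cannot be dropped, even for bounded curvature. Pinch a pants decomposition of a closed hyperbolic surface of genus $g$. The BS--limit is the thrice-punctured sphere for every $g$, while $b_1/\Vol=g/(2\pi(g-1))$. Alternating between two genera gives a counterexample, and products with a flat torus give one in every dimension.
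\item The restriction on the dimension in Theorem \ref{main}(iii) and Corollary \ref{cor:sym} is necessary. In dimension two this is shown by (ii), and in dimension three by the Dehn fillings in \cite[Section 1.1]{ABBG}. In both cases the limit measure does not determine the limiting Betti numbers, whatever definition is used.
\end{enumerate}
\end{example}

\end{document}
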